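# The local arithmetic Siegel–Weil formula at arbitrary level

Claude

*Autonomous unpublished manuscript*

**Abstract.** For unramified unitary groups in odd residue characteristic, we prove the local arithmetic Siegel–Weil formula for every level and every Schwartz function, with no correction term. We also prove the Kudla–Rapoport formula for the moduli-theoretic $\mathcal Z$- and $\mathcal Y$-divisors at every parahoric level. This includes the Iwahori conjecture of Cho, He, Lee and Zhang, with its predicted constants.

## 1. Introduction

### 1.1. Notation

Let $F_0/\mathbb Q_p$ be finite, with $p$ odd, uniformizer $\pi$ and residue field $\mathbb F_q$. Let $F/F_0$ be the unramified quadratic extension. Put $O=O_F$, $\breve O=O_{\breve F}$, $\mathbb F=\overline{\mathbb F}_q$ and $\zeta=-q$. Fix an unramified additive character $\psi$ of $F_0$. Fourier transforms use $\psi(\operatorname{tr}(x,y))$ and self-dual measures.

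Let $V,\mathbb V$ be the two hermitian spaces of dimension $n$, in either order. Put $G=\mathrm U(V)$, $J=\mathrm U(\mathbb V)$ and $\gamma(V)=(-1)^{\operatorname{val}\det V}=-\gamma(\mathbb V)$. Write $V^-$ for $V$ with the negated form, $T(x)$ for the Gram matrix of a tuple $x$, and $\mathbb H$ for the self-dual hyperbolic lattice of rank two. A *vertex lattice of type $t$* satisfies $\pi\Lambda^\vee\subset\Lambda\subset\Lambda^\vee$ and $\dim\Lambda^\vee/\Lambda=t$.

For $b\in\mathrm{Herm}_n(F)$, let $\nu(b)$ be the length of $(O^n+bO^n)/O^n$. For $\phi\in\mathcal S(V^n)$ and nonsingular $T$, put
$$\Phi_\phi(b)=\int_{V^n}\phi(v)\psi(\operatorname{tr}bT(v))\,dv,\qquad 
\operatorname{Den}(T,\phi,X)=\int\Phi_\phi(b)X^{\nu(b)}\psi(-\operatorname{tr}bT)\,db .$$
The last integral is taken over any sufficiently large lattice. It is the local Whittaker polynomial. At $X=q^{-2r}$ it is the weighted representation density of $T$ after adding $\mathbb H^r$ to $V$.

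Write $\operatorname{Den}(T,\phi)$ for its value at $X=1$, and $\operatorname{Den}'(T,\phi)$ for minus its derivative there. Normalize the Haar measure on $G$, and likewise on $J$, so that $\operatorname{Den}(T(v),\phi)=\int_G\phi(gv)\,dg$ for every basis $v$.

Let $\mathcal M_K$, $K\subset G$, be the Rapoport–Zink tower of signature $(1,n-1)$. Let $U$ be an auxiliary hermitian space, possibly zero. A lattice $\Lambda\subset V\oplus U$ defines a $p$-divisible group $X_\Lambda$ on a suitable integral model $\mathcal X$ of $\mathcal M_K$. For $0\ne x\in\mathbb V$ and $u\in U$, let $Z_\Lambda(x+u)$ be the divisor where $x+u$ is a homomorphism to $X_\Lambda$ (see §2). For a vertex lattice $\Lambda\subset V$, the divisors $Z_\Lambda$ and $Z_{\Lambda^\vee}$ are the usual $\mathcal Z$- and $\mathcal Y$-divisors. Put
$$\phi_{\Lambda,u}(v)=1_\Lambda(v+u),\qquad 
\langle D_1,\dots,D_n\rangle=\operatorname{vol}(K)\,\chi(\mathcal X,\mathcal O_{D_1}\otimes^{\mathbb L}\cdots\otimes^{\mathbb L}\mathcal O_{D_n}).$$

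### 1.2. Previous results

At hyperspecial level, the identity between intersection numbers and $\operatorname{Den}'$ was conjectured by Kudla and Rapoport [KR] and proved by Li and Zhang [LZ].

Cho formulated a version with correction terms at maximal parahoric level [C2] and studied its analytic side in [C3]. Cho, He and Zhang [CHZ] proved several cases, and Luo [Luo] proved it by a global argument. Luo lists deeper levels, weighted cycles and local modularity as open problems. He, Zhang and Zhu [HZZ] treat weighted cycles at almost self-dual level in the orthogonal case.

Cho, He, Lee and Zhang [CHLZ] state an explicit conjecture at Iwahori level and prove it in dimension two. They leave open a uniform formulation for general parahoric level. Howard [H2] conjectures a formula for Hecke translates and proves it for $n=2$ and vectors of unit norm.

### 1.3. New results

**Theorem A (arbitrary level).**

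1. *For $0\neq x\in\mathbb V$ there is a unique linear map $\phi\mapsto Z(x,\phi)$ from $\mathcal S(V)$ to $\varinjlim_{\mathcal X}\operatorname{Div}(\mathcal X)\otimes\mathbb C$ such that $Z(x,\phi_{\Lambda,u})=Z_\Lambda(x+u)$ for all $U$, all $u\in U$ and all self-dual $\Lambda\subset V\oplus U$.*
2. *For every basis $x$ of $\mathbb V$ and all $\phi_1,\dots,\phi_n\in\mathcal S(V)$,*
$$\langle Z(x_1,\phi_1),\dots,Z(x_n,\phi_n)\rangle=\operatorname{Den}'(T(x),\phi_1\otimes\cdots\otimes\phi_n).$$

The generic fibre of $Z(x,\phi)$ is the usual weighted special divisor.

Taking $\phi_i=1_{\Lambda_i}$ for arbitrary self-dual $\Lambda_i\subset V$ gives Howard's formula in every dimension, provided the Hecke translates are intersected on a common flat model. If they are first pushed down to hyperspecial level, as in [H2, §1.2], the formula fails for $n=3$ (see §10).

For a vertex lattice that is not self-dual, $Z_\Lambda(x)$ and $Z(x,1_\Lambda)$ differ by a vertical divisor. This is the source of correction terms, which we now determine.

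Call $s=(s_1,\dots,s_n)$ a *type* if $n\ge s_1\ge\dots\ge s_n\ge0$ and all $s_i$ have the same parity. Choose vertex lattices $\Lambda_1\subset\dots\subset\Lambda_n$ of types $s_i$. They lie in $V$ or in $\mathbb V$, according to that parity. For $S\subset\{1,\dots,n\}$, let $\Lambda_i^S$ be $\Lambda_i^\vee$ if $i\in S$ and $\Lambda_i$ otherwise. Put $\phi_s^S=\bigotimes_i1_{\Lambda_i^S}$ and $s(S)=\sum_{i\in S}s_i$.

**Theorem B (parahoric level).** *Let $\Lambda_\bullet$ be a chain of type $t$ in $V$. There are constants $c_s$, indexed by the types in $\mathbb V$, such that for all $S$ and all bases $x$, with $T=T(x)$,*
$$\langle Z_{\Lambda_1^S}(x_1),\dots,Z_{\Lambda_n^S}(x_n)\rangle=\operatorname{Den}'(T,\phi_t^S)+\sum_sc_s\,\zeta^{t(S)-s(S)}\operatorname{Den}(T,\phi_s^S).$$
*A family $(c_s)$ has this property if and only if the right side vanishes at all the test pairs*
$$S=\{k+1,\dots,n\},\qquad T=T_0\oplus\pi^{-1}T_1, \tag{1.1}$$
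*where $T_0,T_1$ are unimodular of sizes $k,n-k$ and $T$ is represented by $\mathbb V$.*

The conditions depend only on $T_0,T_1$ modulo $\pi$, so they form a finite linear system. The left side may be computed on the semistable parahoric Rapoport–Zink space.

For a sequence $\beta$ of integers of one parity, let $1_\beta=\bigotimes_i1_{\Lambda(\beta_i)}$. Here $\Lambda(-t)$ is the vertex lattice of type $t$ in a fixed maximal chain, and $\Lambda(t)$ is its dual.

**Corollary C ([CHLZ, Conjecture 1.1]).** *Let $n=2m$ and $\alpha=(1-n,3-n,\dots,n-1)$. On the Iwahori Rapoport–Zink space, the intersection number of the divisors $Z_{\Lambda(\alpha_i)}(x_i)$ is*
$$\frac{q^{2m^2+m}}{(q+1)^2(q^2-1)^{m-1}}\Big(\operatorname{Den}'(T,1_\alpha)-\sum_\beta(-1)^{k}\Big(\frac1{q^{2k-1}+1}+\frac1{q^{2k}-1}\Big)\operatorname{Den}(T,1_\beta)\Big).$$
*The sum is over $\beta$ with $\beta_i=-\beta_{n+1-i}$, $\beta_{m+1}=0$ and $\beta_{i+1}-\beta_i\in\{0,2\}$, and $k=m-\beta_n/2$.*

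In the notation of [CHLZ], $W_\beta=q^{-n(n-\delta_\beta)}\operatorname{Den}(\cdot,1_\beta)$, and their terms with odd $\beta$ vanish at $T$.

**Theorem D (local modularity).** *For any lattice $\Lambda\subset V\oplus U$ and any complete curve $C$ in the reduced locus of a model carrying $X_\Lambda$, the function $f_\Lambda(y)=C\cdot Z_\Lambda(y)$ extends to a Schwartz function on $\mathbb V\oplus U$, and*
$$\widehat{f_\Lambda}=-\operatorname{vol}(\Lambda)f_{\Lambda^\vee}.$$

This was known at hyperspecial level [LZ], and at maximal parahoric level for special curves and in some further cases [ZZ, CHZ].

We do not treat ramified extensions, $p=2$, or singular $T$.

### 1.4. Method

We show that the difference of the two sides transforms under partial Fourier transform like a vector in the Weil representation. A converse theorem (§7) then shows that it is a representation density for $\mathbb V$. In Theorem A it must vanish, and in Theorem B it is determined by (1.1).

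The horizontal–vertical decomposition and the use of Fourier transforms come from [LZ]. Defining weighted divisors by pullback from a self-dual lattice follows [AGHM, HZZ]. The induction in §7 is modelled on Ikeda's Fourier–Jacobi calculations [Ik]. Restriction to the null cone in §8 goes back to Howe and Rallis. We use the hyperspecial formula only in ranks one and two, except in the example of §10.

## 2. Models and intersection numbers

### 2.1. Models

Fix a vertex lattice $\Lambda_0\subset V$. The Rapoport–Zink space $\mathcal N_{\Lambda_0}$ over $\breve O$ classifies strict formal $O_{F_0}$-modules $X$ with an $O$-action of signature $(1,n-1)$, a polarization of the type of $\Lambda_0$, and a framing by a fixed supersingular $\mathbb X$. It is regular and flat of dimension $n$ [KR, C1].

Let $\mathcal E$ be the canonical lift of the module $\mathbb E$ of signature $(0,1)$. Then $\mathbb V=\operatorname{Hom}^\circ_O(\mathbb E,\mathbb X)$. For open $K\subset\operatorname{Stab}\Lambda_0$, the $K$-orbits of isometries $\eta:\Lambda_0\to\operatorname{Hom}_O(T_p\mathcal E,T_pX)$ form a finite étale cover $\mathcal M_K$ of the generic fibre. The period map to $\mathbb P^{n-1}$ is étale, and its fibres are the isogeny classes [RZ, Ch. 5].

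A *model* is a normal flat formal scheme $\mathcal X$ with generic fibre $\mathcal M_K$ and a proper $J$-equivariant map to $\mathcal N_{\Lambda_0}$. Any two are dominated by a third. Parahoric Rapoport–Zink spaces are models, since they are semistable [Gö].

Let $\Lambda\subset V\oplus U$ be a $K$-stable lattice, and choose a sublattice $\pi^c\Lambda_0\oplus U_0\subset\Lambda$. The quotient defines a finite subgroup of $X\times(\mathcal E\otimes U_0)$ over $\mathcal M_K$. We say that $\mathcal X$ *carries* $X_\Lambda$ if this subgroup extends to a finite flat subgroup, and then $X_\Lambda$ is the quotient. Inclusions of lattices induce isogenies, and $X_{\Lambda^\vee}=X_\Lambda^\vee$.

For finitely many $\Lambda$ there is a *standard model* carrying them. Normalize $\mathcal N_{\Lambda_0}$ in $\mathcal M_K$, take the closure in the projective scheme of finite flat subgroups, and normalize again. An $\mathbb F$-point of the standard model is determined, up to finitely many choices, by the framed groups $X$ and $X_\Lambda$.

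### 2.2. Divisors

Put $N=n+\dim U$. Forgetting polarizations, $X_\Lambda$ defines a map from $\mathcal X$ to the formally smooth Rapoport–Zink space $\mathcal R$ of unpolarized modules of signature $(1,N-1)$, with framings of any height. Let $\mathcal L$ be the rank-one part of the Lie algebra on $\mathcal R$.

For $0\ne y\in\mathbb V\oplus U$, let $Z(y)\subset\mathcal R$ be the locus where $y$ lifts to a homomorphism from $\mathcal E$. By Grothendieck–Messing theory the obstruction to lifting $y$ lies in $\mathcal L$, so $Z(y)$ is locally principal, as in [KR, Prop. 3.5]. Its equation is nonzero because the period map is étale. Thus $Z(y)$ is a Cartier divisor, and
$$\mathcal O(Z(y))|_{Z(y)}\cong\mathcal L|_{Z(y)}. \tag{2.1}$$

Let $Z_\Lambda(y)$ be its pullback. If $y=x+u$ with $x\ne0$, then $Z_\Lambda(y)\subset Z_{\Lambda_0}(\pi^cx)$ for large $c$, so $Z_\Lambda(y)$ is a Cartier divisor on $\mathcal X$. Its generic fibre is the open and closed part of that of $Z_{\Lambda_0}(\pi^cx)$ on which
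$$\phi_{\Lambda,u}(\eta^{-1}x)=1. \tag{2.2}$$

A *classical point* $z$ is a point of the tower over $\overline{\breve F}$. Let $\mu_\Lambda(y,z)$ be the valuation at $z$ of an equation of $Z_\Lambda(y)$, with $\operatorname{val}\pi=1$. The sets $\{y:\mu_\Lambda(y,z)>c\}$ are open subgroups, by rigidity of quasi-isogenies. So $\mu_\Lambda(\cdot,z)$ is locally constant where it is finite.

We use relative Dieudonné theory over perfect rings [ACZ]. Write the Dieudonné module as $M_0\oplus M_1$, with Verschiebung $\mathsf V$ and $M_0/\mathsf VM_1=\mathcal L$. Put $A=\mathsf VM_1$, $B=M_0$ and $\tau=\pi\mathsf V^{-2}$. Then $\tau$ is the $q^2$-Frobenius on the scalar extension of $\mathbb V\oplus U$. Perfect points of $\mathcal R$ are the pairs of lattices
$$A\subset B\supset\tau A\qquad\text{with both quotients of rank one.}$$

Here $Z(y)$ is the locus $y\in A$. The corresponding divisor $Z^\vee(y)$ for the dual group is the locus where the functional $(\cdot,y)$ is integral on $B$. Their normal bundles are $\mathcal L=B/A$ and $\mathcal L'=(\mathsf VM_0/\pi M_1)^{-1}$. Applying Frobenius gives
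$$\mathcal L'^{\,-q}\cong B/\tau A. \tag{2.3}$$

For $X_\Lambda$, the ratio $\operatorname{vol}(A_\Lambda)/\operatorname{vol}(\Lambda)$ is independent of $\Lambda$, by comparing degrees of isogenies. Duality gives $\operatorname{vol}(A_{\Lambda^\vee})\operatorname{vol}(B_\Lambda)=1$. Hence
$$q\operatorname{vol}(A_\Lambda)=\operatorname{vol}(\Lambda). \tag{2.4}$$

### 2.3. Intersection numbers

Call $x^\flat=(x_1,\dots,x_{n-1})$ *nondegenerate* if $\det T(x^\flat)\neq0$, and then write $W$ for its span. Every lattice in $\mathbb V$ contains such a tuple.

**Lemma 2.1.** *For nondegenerate $x^\flat$, the formal scheme $Y=\bigcap_{i<n}Z_{\Lambda_0}(x_i)$ is proper over $\operatorname{Spf}\breve O$, with finite reduced generic fibre. For a basis $x$, the intersection $\bigcap_{i\le n}Z_{\Lambda_0}(x_i)$ is a proper scheme over some $\breve O/\pi^c$.*

*Proof.* This is the argument of [LZ, §§2.9, 5.1]. We may work on $\mathcal N_{\Lambda_0}$. Let $L$ be the lattice spanned by $x^\flat$. At an $\mathbb F$-point of $Y$, the lattice $A$ contains $L$, projects into $L^\vee\otimes\breve O$, and has fixed volume. So it lies between two fixed lattices, and $Y_{\rm red}$ is proper.

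Given $\operatorname{Spf}\mathbb F[[t]]\to Y$, the group $X$ is isogenous to the product of $\mathcal E\otimes L$ and a rigid group of rank one over $O$. The framing therefore extends over $\operatorname{Spec}\mathbb F[[t]]$, and the map factors through $Y_{\rm red}$. Thus $Y$ is $\pi$-adic.

The generic fibre lies over the reduced point of $\mathbb P^{n-1}$ cut out by $n-1$ independent hyperplanes. For a basis, it is empty. ∎

**Lemma 2.2.** *Let $x$ be a basis, $y_i=x_i+u_i$ and $D_i=Z_{\Lambda_i}(y_i)$.*

(a) *$\langle D_1,\dots,D_n\rangle$ is additive in each divisor and independent of the model.*

(b) *If $x^\flat$ is nondegenerate, there is a $1$-cycle $C$ on $\mathcal X_{\rm red}$, depending only on $D_1,\dots,D_{n-1}$, with*
$$\langle D_1,\dots,D_n\rangle=\operatorname{vol}(K)\Big(C\cdot D_n+\sum_z\mu_{\Lambda_n}(y_n,z)\Big).$$
*Here $z$ runs over the geometric points of the generic fibre of $\bigcap_{i<n}D_i$.*

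(c) *The intersection number is locally constant in $x$. It is unchanged by $y\mapsto ya$ if $a\in\mathrm{GL}_n(F)$ preserves $\prod\Lambda_i$.*

(d) *It vanishes unless each $(y_i,y_j)$ lies in the ideal generated by $(\Lambda_i,\Lambda_j)$.*

*Proof.* Work on a quasi-compact open containing the relevant intersection. Let $\mathcal G$ be a coherent sheaf, and let $\mathcal G'$ be its subsheaf killed by a power of the ideal of $D$. Then
$$[\mathcal G\otimes^{\mathbb L}\mathcal O_D]=[(\mathcal G/\mathcal G')|_D]+[\mathcal G'](1-[\mathcal O(-D)]).$$
So cutting $\mathcal G$ by $j$ divisors gives a sum of terms supported on their intersection, each a sheaf of dimension at most $\dim\mathcal G-j+e$ times $e$ factors $1-[\text{line bundle}]$. On the supports in Lemma 2.1, each such factor lowers dimension by one.

For $\mathcal G=\mathcal O$ and $j=n-1$ we get a $1$-cycle. Its horizontal multiplicities are one by Lemma 2.1, which proves (b). For $j=n$ we get a $0$-cycle, so one further factor gives zero. This proves additivity.

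Similarly, sheaves of dimension less than $n$ contribute zero, and a vector bundle contributes its rank times the intersection number. For a map $f$ of models, $f_*\mathcal O$ becomes a vector bundle modulo torsion after an admissible blow-up, and the higher direct images are $\pi$-power torsion. The projection formula now completes (a).

For (c), let $\mathcal I$ be the ideal of $Y=\bigcap D_i$, and put $E=\bigoplus\mathcal O(-D_i)$. The subcomplex $\mathcal I^{c-\bullet}\bigwedge^\bullet E$ of the Koszul complex is acyclic for large $c$ [Se, IV.A]. So the Euler characteristic depends only on $\mathcal I$ and $E|_Y$. By (2.1), for fixed lattices it depends only on $\mathcal I$.

The substitution $y\mapsto ya$ preserves $\mathcal I$ (compare [H1]). So does a small change of $x$: all the resulting intersections lie in one proper scheme, over which every sufficiently small vector is a homomorphism.

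For (d), if $c\Lambda_i\subset\Lambda_j^\vee$, then at a common point $c(y_i,y_j)\in\operatorname{End}_O(\mathbb E)=O$. ∎

## 3. Local modularity

*Proof of Theorem D.* For a complete curve $C\to\mathcal R_{\rm red}$, let $f(y)$ and $f^\vee(y)$ be the degrees of $\mathcal O(Z(y))$ and $\mathcal O(Z^\vee(y))$ on $C$. By (2.4), it suffices to show that these extend to Schwartz functions with
$$\widehat f=-q\operatorname{vol}(A)f^\vee. \tag{3.1}$$
Adding copies of $\mathcal E$, we may assume $N\geq3$. We pass freely to perfections, which replaces Picard groups by $\operatorname{Pic}[1/p]$.

*Two families of lines.* Fix an $O$-lattice $L$ in $\mathbb V\oplus U$.

In family I, $B=L\otimes\breve O$, and $A$ varies in a $\mathbb P^{N-1}$. On a line, $\deg\mathcal L=1$, and $\deg\mathcal L'=-q$ by (2.3). If $y\notin L$, then $Z(y)$ misses the family. If $y\in L$, it contains a line, on which (2.1) computes the degree. The divisor $Z^\vee(y)$ contains the family if $y\in L^\vee$, and misses it otherwise. Thus on every line
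$$f=1_L,\qquad f^\vee=-q\,1_{L^\vee},\qquad \operatorname{vol}(A)=q^{-2}\operatorname{vol}(L).$$

In family II, $A=L\otimes\breve O$, and $B$ varies. The same argument gives
$$f=-1_L,\qquad f^\vee=q^{-1}1_{L^\vee},\qquad \operatorname{vol}(A)=\operatorname{vol}(L).$$
In both cases (3.1) holds.

*Reduction to lines.* Let $(A,B)$ be the geometric generic point of $C$. If $A$ or $B$ is $\tau$-stable, then $C$ lies in one of these families.

Otherwise, extend $A\subset B$ upward by $M\mapsto M+\tau M$ and downward by $M\mapsto M\cap\tau^{-1}M$, until both ends are $\tau$-stable. This terminates because the lattices lie between two fixed $\tau$-stable lattices. We get a chain $A_0\subset\dots\subset A_m$ with steps of length one and $\tau A_j\subset A_{j+1}$. The ends come from $O$-lattices $L^-\subset L^+$. Since $A_m=\sum_j\tau^jA_1$ and $\pi A_1\subset A_0$, we have $\pi L^+\subset L^-$.

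Let $\mathcal B$ be the projective variety of full flags in $(L^+/L^-)\otimes\mathbb F$ with $\tau A_j\subset A_{j+1}$. Its perfection maps to $\mathcal R$ by selecting the two members in the positions of $A$ and $B$. A finite cover of $C$ lifts to it.

Stratify $\mathcal B$ by specifying the $\tau$-stable members of the flag. Between two consecutive such members, the flag is generated under $\tau$ by a line contained in no rational hyperplane. So each stratum is a product of complements of all rational hyperplanes in projective spaces. In particular it is open in an affine space, and has trivial $\mathrm{CH}_1$ unless it is a curve.

By the localization sequence, $\mathrm{CH}_1(\mathcal B)$ is generated by the closures of the one-dimensional strata. On each closure only one member of the flag moves. Its image in $\mathcal R$ is therefore a point or a line of family I or II. Since $\operatorname{vol}(A)$ is constant on $\mathcal B$, (3.1) follows. ∎

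## 4. Proof of Theorem A(1)

For an integral lattice $L\subset V$, the lattice
$$\Lambda_L=\{(a,b)\in L^\vee\oplus L^\vee:a-b\in L\}\subset V\oplus V^- \tag{4.1}$$
is self-dual, and $\phi_{\Lambda_L,u}=1_{u+L}$ for $u\in L^\vee$. These functions span $\mathcal S(V)$, which proves uniqueness.

Adding a self-dual summand to $U$ and $\Lambda$ changes neither the function nor the divisor. So finitely many self-dual lattices may be placed in one space $V\oplus U$. It remains to prove the following.

**Proposition 4.1.** *If the $\Lambda_i\subset V\oplus U$ are self-dual and $\sum a_i\phi_{\Lambda_i,u_i}=0$, then $\sum a_iZ_{\Lambda_i}(x+u_i)=0$.*

We need a dimension bound. Say that lattices $A,A'$ are *$d$-close* if each has colength at most $d$ in $A+A'$.

**Lemma 4.2.** *Suppose the points of a subvariety of a hyperspecial Rapoport–Zink space are pairwise $d$-close. Then its dimension is at most $2d+2$.*

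*Proof.* By [VW], the reduced locus is a locally finite union of strata indexed by vertex lattices $L$. If $L$ has type $2i+1$, the stratum has dimension $i$. At its points, the chain of §3 runs from $L$ to $L^\vee$. Thus, modulo $L$, we have $A=\langle a,\tau a,\dots,\tau^{i-1}a\rangle$, where the $\tau^ja$ span $(L^\vee/L)\otimes\mathbb F$.

We may work in one stratum and assume $i>d$. Fix one point, with generator $a$, and let $b$ be a generator for another. The dimensions $\delta_j=\dim\langle\tau^la,\tau^lb:l<j\rangle$ increase strictly until they reach $2i+1$. Since $\delta_i\le i+d$, we get $\delta_{d+1}\le2d+1$.

Hence there is a relation $\sum_{l\le d}(c_l\tau^la+c'_l\tau^lb)=0$, and necessarily $c'\ne0$. For given $(c,c')\in\mathbb F^{2d+2}$ it has finitely many solutions $b$. ∎

*Proof of Proposition 4.1.* We may take $a_i\in\mathbb Z$. The divisor is vertical by (2.2). On a normal flat formal scheme, a function of absolute value one on the generic fibre is a unit [dJ, Thm. 7.4.1]. So it suffices to show that
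$$\sum a_i\,\mu_{\Lambda_i}(x+u_i,z)=0 \tag{4.2}$$
whenever all terms are finite.

We may enlarge $V$ to $V\oplus V'$ and $U$ to $U\oplus U'$, adding one fixed self-dual lattice in $V'\oplus U'$ to every $\Lambda_i$. The linear relation persists. The terms of (4.2) do not change if $z$ is replaced by its product with $\mathcal E\otimes V'$, taken up to isogeny.

So assume first that $\Lambda_0$ is self-dual, and then add $\mathbb H^r$ to $\Lambda_0$ and to all $\Lambda_i$. The colengths of $\Lambda_i\cap(\Lambda_0\oplus U_0)$ in these two lattices are independent of $r$.

Let $\mathcal X$ be the standard model. By Lemma 4.2, the fibres of $\mathcal X_{\rm red}\to\mathcal N_{\Lambda_0,\rm red}$ have dimension bounded independently of $r$. The base has dimension at most $(n-1)/2$. For large $r$ we therefore have
$$\dim\mathcal X_{\rm red}<n-1 .$$

Let $R$ be the complete local ring at the specialization of $z$, and let $\mathfrak p$ be a minimal prime over $\pi R$. The vectors of $\mathbb V$ that extend to quasi-homomorphisms over $\operatorname{Spec}R/\mathfrak p$ form a subspace. It is a proper subspace, by Lemma 2.1 and $\dim R/\mathfrak p=n-1$.

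For $x$ outside these finitely many subspaces, no $Z_{\Lambda_i}(x+u_i)$ has a vertical component in $\operatorname{Spec}R$. Then (4.2) holds. Such $x$ are dense, and local constancy of $\mu$ finishes the proof. ∎

## 5. Multiplicities at CM points

Fix a nondegenerate $x^\flat$, and write $\mathbb V=W\oplus\mathbb V_1$. The classical points at which $W$ lifts form one isogeny class, that of $(\mathcal E\otimes W)\times\mathcal E'$, where $\mathcal E'$ is the canonical lift of signature $(1,0)$.

Fix one such point $z_0$. It identifies $V$ with $W\oplus V_1$, and the lines $V_1,\mathbb V_1$ are not isometric. Put $W'=W\oplus U$.

For $e\in\mathbb Z$ and $\phi\in\mathcal S(V\oplus U)$, define
$$\kappa_e=\sum_{j\ge e}q^j1_{\pi^jO_{F_0}},\qquad 
\mathcal G_e\phi(w+x')=\frac q{q+1}\int_{V_1}\phi(w+v)\,\kappa_e\big((x',x')-(v,v)\big)\,dv,$$
where $w\in W'$ and $0\ne x'\in\mathbb V_1$.

The valuation of a rank-one lattice means that of the norm of a generator. Let $e(\Lambda)$ be the mean of the valuations of $\Lambda\cap V_1$ and $\operatorname{pr}_{V_1}\Lambda$. It is an integer, and $e(\Lambda^\vee)=-e(\Lambda)$.

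**Lemma 5.1.**

(a) *$\mu_\Lambda(\cdot,z_0)=\mathcal G_{e(\Lambda)}1_\Lambda$ for every lattice $\Lambda\subset V\oplus U$.*

(b) *$(\mathcal G_e-\mathcal G_0)\phi$ is a Schwartz function, with Fourier transform $-(\mathcal G_{-e}-\mathcal G_0)\widehat\phi$.*

*Proof.* (a) Neither side involves the form on $W'$. Both are unchanged if we rescale the polarization of $\mathcal E'$. So assume $e(\Lambda)=0$. Then $\Lambda\cap V_1$ has valuation $s\ge0$, and $m=\operatorname{val}(x',x')$ has the opposite parity.

If $s=0$, then $\Lambda$ splits along $W'\oplus V_1$. Both sides equal $1_\Lambda(w)\max(0,\frac{m+1}2)$, by Gross's formula for the canonical lift.

If $s>0$, elementary divisors give $\Lambda=\langle w_0+v_0,\pi^sv_0\rangle\oplus\Lambda'$, with $\Lambda'\subset W'$, $w_0\in W'$, and $v_0\in V_1$ of valuation $-s$. The summand $\Lambda'$ contributes its characteristic function to both sides, so we discard it.

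Choose the form on $Fw_0$ so that $(w_0,w_0)=-(v_0,v_0)$. Then $\Lambda$ is self-dual of rank two. The point lies on the quasi-canonical divisor $Z(\pi^sw_0)-Z(\pi^{s-1}w_0)$, which is the formal spectrum of a discrete valuation ring of degree $d_s=q^{s-1}(q+1)$.

In rank two, the intersection number for a lattice with invariants $a\le b$ is $\frac12\sum_{j=0}^aq^j(a+b+1-2j)$. For these facts see [KR, §§5, 8], and [LZ] for general $F_0$. Put $l=\min(m,\operatorname{val}(w,w))$. Taking the difference of two such numbers gives
$$\mu_\Lambda(w+x',z_0)=\begin{cases}d_s^{-1}\sum_{j=0}^{l}q^j,&l<s,\\[2pt] d_s^{-1}\sum_{j=0}^{s-1}q^j+\frac{m-s+1}2,&l\ge s.\end{cases}$$

If $w\notin Ow_0$, both sides vanish. Otherwise the integral defining $\mathcal G_0$ is over a coset of $\Lambda\cap V_1$, of volume $q^{-s}$. If $l<s$, the argument of $\kappa_0$ has constant valuation $l$, which gives the first line. If $l\ge s$, the coset is $\Lambda\cap V_1$. The terms $s\le j\le m$ then contribute alternately $\frac q{q+1}$ and $\frac1{q+1}$, which gives the second line.

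(b) The plane $\mathbb V_1\oplus V_1^-$ is anisotropic. Its vectors with norm in $\pi^jO$ form a lattice $P_j$, with $P_j^\vee=P_{-1-j}$ and volume $q^{-1-2j}$. So Fourier transform exchanges $q^j1_{P_j}$ and $q^{-1-j}1_{P_{-1-j}}$. It therefore carries the kernel $\kappa_e-\kappa_0$ to $-(\kappa_{-e}-\kappa_0)$. Now apply Plancherel's formula. ∎

## 6. The Fourier transform of the difference

Let $\mathcal F_i$ be Fourier transform in the $i$-th variable. Keep the notation of §5. For $\phi\in\mathcal S(V^n)$, $w\in W$ and $0\ne x'\in\mathbb V_1$, put
$$\operatorname{Hor}_\phi(x^\flat,w+x')=\frac q{q+1}\int_G\int_{V_1}\phi(gx^\flat,g(w+v))\,\kappa_0\big((x',x')-(v,v)\big)\,dv\,dg .$$

**Proposition 6.1.** *For nondegenerate $x^\flat$, the function $\Theta_\phi(x)=\operatorname{Den}'(T(x),\phi)-\operatorname{Hor}_\phi(x)$ extends to a Schwartz function of $x_n$. Moreover $\mathcal F_n\Theta_\phi=-\Theta_{\mathcal F_n\phi}$.*

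*Proof.* Put $d=b_{nn}$ and $\delta(b)=\nu(b)-\nu(d)$. Define a distribution $\widetilde\Theta_\phi$ on $\mathbb V^n$ by
$$\int\widetilde\Theta_\phi\,\overline\varphi=-\int\Phi_\phi(b)\overline{\Phi_\varphi(b)}\,\delta(b)\,db,\qquad\varphi\in\mathcal S(\mathbb V^n). \tag{6.1}$$
This converges absolutely. Indeed $\Phi_\phi,\Phi_\varphi\ll q^{-n\nu}$ and $0\le\delta\le\nu$, and the Siegel series $\int q^{-s\nu(b)}db$ converges for $s>2n-1$.

Write $\operatorname{tr}bT(v)=Q(v^\flat)+\operatorname{tr}(v_n,\ell)+d(v_n,v_n)$, where $\ell$ is a linear combination of $v_1,\dots,v_{n-1}$. For $d\neq0$, define $b'$ by
$$\operatorname{tr}b'T(v)=Q(v^\flat)-d^{-1}(v_n+\ell,v_n+\ell).$$
Completing the square and computing the Jacobian give
$$\Phi_{\mathcal F_n\phi}(b)=\gamma(V)\,\zeta^{\dim V\cdot\operatorname{val}d}\,\Phi_\phi(b'),\qquad db'=q^{2n\operatorname{val}d}\,db. \tag{6.2}$$

For the self-dual lattice of rank one, $\Phi=\zeta^{-\nu}$. So (6.2) gives $\nu(b')=\nu(b)+\operatorname{val}d$, and hence $\delta(b')=\delta(b)$. Substitute $b'$ for $b$ in (6.1) and use $\gamma(V)\gamma(\mathbb V)=-1$. We obtain
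$$\mathcal F_n\widetilde\Theta_\phi=-\widetilde\Theta_{\mathcal F_n\phi}.$$

Next, the Fourier transform of $-\nu(d)=\sum_{j\ge0}(1_{\pi^{-j}O_{F_0}}(d)-1)$ equals $\kappa_0$ away from zero. The function $\operatorname{Den}(\cdot,\phi)$ vanishes near $T(x)$ for every basis $x$ of $\mathbb V$. So, for bases with $x^\flat$ nondegenerate, the Fourier transform of $-\nu(d)\Phi_\phi(b)$ at $T(x)$ is
$$\int_{F_0}\operatorname{Den}(T(x)-cE_{nn},\phi)\,\kappa_0(c)\,dc .$$
The norm map sends $dv$ on $V_1$ to $(1+q^{-1})\,dc$ on its image. This integral is therefore $\operatorname{Hor}_\phi(x)$. Thus $\widetilde\Theta_\phi$ equals the locally constant function $\Theta_\phi$ on this open set.

Finally, $\Phi_\phi\delta$ is invariant under translation by a lattice. So $T(x)$ is bounded on the support of $\widetilde\Theta_\phi$. When $x^\flat$ lies in a compact open set of nondegenerate tuples, this confines $x_n$ to a fixed lattice. The same holds for $\mathcal F_n\widetilde\Theta_\phi$, so $\widetilde\Theta_\phi$ is also invariant under translating $x_n$ by a fixed lattice. It is therefore a locally constant function there, Schwartz in $x_n$, and the distributional identity holds pointwise. ∎

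Fix $D_i=Z_{\Lambda_i}(x_i+u_i)$ for $i<n$, and put $\phi^\flat=\bigotimes_{i<n}\phi_{\Lambda_i,u_i}$. For any lattice $\Lambda\subset V\oplus U$, define
$$\Delta_\Lambda(x_n+u)=\langle D_1,\dots,D_{n-1},Z_\Lambda(x_n+u)\rangle-\operatorname{Den}'(T(x),\phi^\flat\otimes\phi_{\Lambda,u}).$$

**Proposition 6.2.** *For nondegenerate $x^\flat$, the function $\Delta_\Lambda$ extends to a Schwartz function on $\mathbb V\oplus U$, and $\widehat{\Delta_\Lambda}=-\operatorname{vol}(\Lambda)\Delta_{\Lambda^\vee}$.*

*Proof.* The points of $\mathcal M_K$ isogenous to $z_0$ are indexed by $K\backslash G$. At the point $g$, the lattice $\Lambda$ corresponds to $g^{-1}\Lambda$. By (2.2), this point lies on $\bigcap_{i<n}D_i$ exactly when $\phi^\flat(gx^\flat)=1$. Lemmas 2.2(b) and 5.1(a) therefore give, for $y=x_n+u$,
$$\Delta_\Lambda(y)=\operatorname{vol}(K)\,C\cdot Z_\Lambda(y)+\int_G\phi^\flat(gx^\flat)\,(\mathcal G_{e(g^{-1}\Lambda)}-\mathcal G_0)1_{g^{-1}\Lambda}(y)\,dg-\Theta_{\phi^\flat\otimes\phi_{\Lambda,u}}(x).$$
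The integral is a finite sum. Each of the three terms has the required property, by Theorem D, Lemma 5.1(b) and Proposition 6.1 respectively. ∎

## 7. A converse theorem

Let $\mathbf H=\mathrm U(n,n)$, with Siegel parabolic $\mathbf P$ and standard hyperspecial subgroup $\mathbf K$. It acts on $\mathcal S(\mathbb V^n)$ by the Weil representation with unramified splitting character [Ku]:
$$m(a)\varphi(x)=\zeta^{-\dim\mathbb V\cdot\operatorname{val}\det a}\varphi(xa),\qquad n(b)\varphi(x)=\psi(\operatorname{tr}bT(x))\varphi(x),\qquad w_i=\gamma(\mathbb V)\mathcal F_i.$$
The same formulas apply to any hermitian space, and orthogonal sums give tensor products. Let $\mathbf B\subset\mathbf P$ be the Borel subgroup with $a$ upper triangular, and let $\mathbf I\subset\mathbf K$ be the corresponding Iwahori subgroup.

Let $\operatorname{Fun}(\mathbb V)$ be the space of $J$-invariant functions on bases of $\mathbb V$. The group $\mathbf P$ acts on it by the formulas above. Let $R(\mathbb V)$ be the subspace of functions
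$$x\mapsto\operatorname{Den}(T(x),\varphi)=\int_J\varphi(gx)\,dg,\qquad\varphi\in\mathcal S(\mathbb V^n).$$

Let $\sigma$ be a smooth representation of $\mathbf H$ or of $\mathbf K$. Call a linear map $\sigma\to\operatorname{Fun}(\mathbb V)$, $\xi\mapsto f_\xi$, *compatible* if:

1. it is equivariant for $\mathbf P$, respectively $\mathbf P\cap\mathbf K$;
2. for nondegenerate $x^\flat$, the function $f_\xi(x^\flat,\cdot)$ extends to a Schwartz function, and $f_{w_n\xi}(x^\flat,\cdot)=\gamma(\mathbb V)\widehat{f_\xi(x^\flat,\cdot)}$.

The map $\mathcal S(\mathbb V^n)\to R(\mathbb V)$ is compatible, because a nondegenerate $x^\flat$ has compact stabilizer.

**Theorem 7.1.** *Every compatible map has image in $R(\mathbb V)$.*

*Proof.* **Step 1: from $\mathbf K$ to $\mathbf H$.** Since $\mathbf H=\mathbf{PK}$, a compatible map on a representation $\sigma$ of $\mathbf K$ extends $\mathbf P$-equivariantly to the compact induction $\operatorname{ind}_{\mathbf K}^{\mathbf H}\sigma$. We check condition 2.

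Let $\mathbf Q$ be the parabolic generated by $\mathbf B$, $\mathrm{GL}_{n-1}$ and $w_n$. Each $h\in\mathbf Q$ acts in the Weil representation by a formula
$$(h\varphi)(x^\flat,\cdot)=c(h,x^\flat)\,\varphi(x^\flat a_h,\cdot),$$
where $a_h\in \mathrm{GL}_{n-1}(F)$ and $c(h,x^\flat)$ is an operator on $\mathcal S(\mathbb V)$. This formula defines an action of $\mathbf Q$ on the space $\operatorname{Fun}'$ of all maps from nondegenerate tuples $x^\flat$ to $\mathcal S(\mathbb V)$.

Compatibility implies that $\sigma\to\operatorname{Fun}'$ is $(\mathbf Q\cap\mathbf K)$-equivariant. The induced representation is spanned by the $b\xi$ with $b\in\mathbf B$ and $\xi\in\sigma$. Write $w_nb=b'k$ with $b'\in\mathbf B$ and $k\in\mathbf Q\cap\mathbf K$. Then $f_{w_nb\xi}=b'kf_\xi=w_nf_{b\xi}$, as required.

Now let $\sigma$ be a representation of $\mathbf H$. The $f_\xi$ are locally constant, by smoothness under $\mathrm{GL}_n$. So the kernel of a compatible map is stable under $w_n$ as well as $\mathbf P$, hence under $\mathbf H$. The image $\Pi$ of $\sigma\oplus\mathcal S(\mathbb V^n)$ is thus a smooth representation containing $R=R(\mathbb V)$.

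We prove $\Pi=R$ by induction on $n$. For $n=1$ this follows from condition 2, since $J$ is compact.

**Step 2: $\mathrm{SU}(n,n)$ acts trivially on $\Pi/R$.** Let $e\in\mathbb V$ be anisotropic, and put $\mathbb V'=e^\perp$. For $f\in\Pi$, consider $f(e,c+x')$, with $c\in(Fe)^{n-1}$ and $x'$ a basis of $\mathbb V'$. Smoothness under $\mathbf P$ shows that this lies in $\mathcal S((Fe)^{n-1})\otimes\operatorname{Fun}(\mathbb V')$.

By Plancherel's formula, the map
$$\Pi\otimes\overline{\mathcal S((Fe)^{n-1})}\to\operatorname{Fun}(\mathbb V'),\qquad f\otimes\bar\beta\mapsto\int f(e,c+\cdot)\,\overline{\beta(c)}\,dc,$$
is compatible for $\mathrm U(n-1,n-1)$. By induction, $f(e,\cdot)$ is the $\mathrm U(\mathbb V')$-average of some $\varphi'\in\mathcal S(\mathbb V^{n-1})$.

Tensor $\varphi'$ with the characteristic function of a small neighbourhood of $e$, and average over $J$. After scaling, we get $f'\in R$ with $f'(e,\cdot)=f(e,\cdot)$. By $J$-invariance and smoothness, $f=f'$ whenever $(x_1,x_1)$ is close to $(e,e)$.

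Both $\Pi$ and $R$ are stable under multiplication by $h((x_1,x_1))$ for $h\in C_c^\infty(F_0)$, through the action of the group of elements $n(bE_{11})$. A partition of unity shows that $hf\in R$ for $h\in C_c^\infty(F_0^\times)$. The function $n(bE_{11})f-f$ has this form. So this root group acts trivially on $\Pi/R$, and so does its normal closure $\mathrm{SU}(n,n)$.

**Step 3: spherical vectors.** By Step 2 and averaging, it suffices to show that every $f\in\Pi$ fixed by $\mathbf K\cap\mathrm{SU}(n,n)$ lies in $R$. Such an $f$ is supported on bases with integral Gram matrix.

If $f\ne0$, choose $x$ in its support with $\operatorname{val}\det T(x)$ minimal. Using $\mathrm{SL}_n(O)$, assume that $x$ is orthogonal and that $a=\operatorname{val}(x_n,x_n)$ is the largest valuation.

By minimality, $f(x^\flat,\cdot)$ is supported in $W\oplus Ox_n$. It equals its Fourier transform up to sign,  so it is invariant under translation by $\pi^{-a}Ox_n$. This forces $a=0$, so $x$ spans a self-dual lattice $M$.

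It also shows that $f$ is unchanged when $x_n$ is multiplied by a unit. Thus $f$ is a nonzero constant on all bases of self-dual lattices. Subtract the multiple of $\operatorname{Den}(\cdot,1_{M^n})$ with the same value there. By what we have just proved, the difference is zero. ∎

## 8. Proof of Theorem A(2)

**Lemma 8.1.** *Let $\mathbb U=\mathbb V\oplus V^-$. Then $\mathcal S(\mathbb U^n)^{\mathbf K}=0$.*

*Proof.* The space $\mathbb U$ is nonsplit of dimension $2n$. A maximal isotropic subspace $Y$ thus has dimension $n-1$, and $Y^\perp/Y$ is an anisotropic plane.

Let $f$ be $\mathbf K$-fixed, and let $y^\flat\in\mathbb U^{n-1}$. On $Y^\perp/Y$ define
$$h(y)=\int_Yf(y^\flat,y+y')\,dy'.$$
This function is supported on the lattice $P_0$ of vectors of integral norm, and $\widehat h=-h$. It is therefore invariant under $P_0^\vee\supsetneq P_0$. Hence $h=0$.

On $Y^n$, the value of $f$ depends only on the $O$-module $M$ spanned by the tuple. Suppose it is not identically zero, and choose a maximal $M$ with $f(M)\ne0$. By local constancy, $M$ has full rank in $Y$. Take a basis of $M$ as $y^\flat$. Maximality gives $h(0)=\operatorname{vol}(M)f(M)\neq0$, a contradiction.

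So $f$ vanishes where $T(y)=0$. By compactness it vanishes where $T(y)\in\pi^{2c}\mathrm{Herm}_n(O)$, for some $c$. Put $a=m(\pi^c)$. Then $af$ has zero average over the integral elements $n(b)$, hence over $\mathbf I$. Thus $f$ is killed by the Hecke operator $\mathbf Ia\mathbf I$. Every such double coset is invertible in the Iwahori–Hecke algebra, so $f=0$. ∎

Choose an integral lattice $L$ so small that all $\phi_i$ lie in $\mathbb C[L^\vee/L]$. The space $\sigma=\mathbb C[L^\vee/L]^{\otimes n}$ is $\mathbf K$-stable. Let $\Delta:\sigma\to\operatorname{Fun}(\mathbb V)$ be the difference of the two sides of Theorem A(2). We compute it with the single lattice $\Lambda_L$ of (4.1).

The geometric side is $(\mathbf P\cap\mathbf K)$-equivariant by Lemma 2.2(c) and (d). So is the analytic side, since $\nu$ is invariant under integral translations and under $\mathrm{GL}_n(O)$.

Apply Proposition 6.2 to the self-dual lattice $\Lambda_L$, and undo the Fourier transform in the auxiliary variable $u$. This gives $\mathcal F_n\Delta=-\Delta\mathcal F_n$. Since $\gamma(\mathbb V)=-\gamma(V)$, the map $\Delta$ is compatible.

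By Theorem 7.1, $\Delta$ is a $\mathbf K$-map $\sigma\to R(\mathbb V)$. It lifts to $\mathcal S(\mathbb V^n)$ because $\mathbf K$ is compact. A lift is a $\mathbf K$-fixed vector in $\overline\sigma\otimes\mathcal S(\mathbb V^n)\subset\mathcal S(\mathbb U^n)$. It is zero by Lemma 8.1, so $\Delta=0$. ∎

## 9. Parahoric level

### 9.1. Existence of the correction term

The function $\phi_t=\phi_t^\emptyset$ is $\mathbf I$-fixed. Let $\widetilde W$ be the group generated by the $w_i$ and the permutations, and put $w_S=\prod_{i\in S}w_i$. Then $w_S\phi_t=\zeta^{-t(S)}\phi_t^S$.

For $w\in\widetilde W$, write $w\phi_t=c\bigotimes1_{M_i}$ and put
$$f_w(x)=c\,\langle Z_{M_1}(x_1),\dots,Z_{M_n}(x_n)\rangle-\operatorname{Den}'(T(x),w\phi_t).$$
This family is equivariant for permutations. It is equivariant for $w_n$ by Proposition 6.2.

By Lemma 2.2(c) and (d), $f_w$ is fixed by $\mathbf P\cap w\mathbf Iw^{-1}$. The Bruhat decomposition then shows that $w\mathbf I\mapsto f_w$ extends to a $(\mathbf P\cap\mathbf K)$-map $\mathbb C[\mathbf K/\mathbf I]\to\operatorname{Fun}(\mathbb V)$.

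As an element of $\operatorname{Fun}'$, the function $f_w$ is also fixed by $\mathbf Q\cap w\mathbf Iw^{-1}$. Indeed $\mathbf Q$ has only one root group outside $\mathbf P$, and $w_n$ conjugates it into $\mathbf P$. So the same assignment extends to a $(\mathbf Q\cap\mathbf K)$-map into $\operatorname{Fun}'$.

The two extensions agree, because $\mathbf K=(\mathbf B\cap\mathbf K)\widetilde W\mathbf I$. Our map is therefore compatible. Theorem 7.1 gives
$$f_1\in R(\mathbb V)^{\mathbf I},\qquad f_w=wf_1. \tag{9.1}$$

### 9.2. Iwahori-fixed densities

**Lemma 9.1.** *The densities of the $\phi_s$, for types $s$ in $\mathbb V$, span $R(\mathbb V)^{\mathbf I}$. An element $f$ of this space is zero if $(w_Sf)(T)=0$ at all the test pairs (1.1).*

*Proof.* We treat $\mathcal H=R(V)^{\mathbf I}\oplus R(\mathbb V)^{\mathbf I}$, viewed as a space of functions of $T$, and allow both parities throughout.

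*A polynomial model.* Diagonalize $b$ integrally, so that $\operatorname{tr}bT(v)=\sum d_j((va)_j,(va)_j)$ with $a\in\mathrm{GL}_n(O)$. The columns of $a$ with $d_j\notin O$ span a subspace of $\mathbb F_{q^2}^n$ that depends only on $b$. Let $S(b)\subset\{1,\dots,n\}$ index the coordinate subspace in its upper triangular orbit.

Suppose $\varphi$ is $\mathbf I$-fixed. Applying (6.2) in the nonintegral coordinates shows that $\Phi_\varphi(b)$ is $\gamma^{|S(b)|}\zeta^{-n\nu(b)}$ times the integral of $\varphi$ over $\{v_j=0,\ j\in S(b)\}$. For $e_s=q^{\sum s_j}\phi_s$, this reads
$$\Phi_{e_s}(b)=\zeta^{-n\nu(b)}\zeta^{s(S(b))}. \tag{9.2}$$

So $\mathcal H$ embeds in the functions on subsets of $\{1,\dots,n\}$. Identify the dual of that function space with the space $\mathcal P_n$ of polynomials in $u_1,\dots,u_n$ of degree at most one in each variable. Under this identification, $e_s$ is evaluation at $u_j=\zeta^{s_j-n}$.

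Averaging over $\mathrm{GL}_2(O)$ in positions $i,i+1$ fixes $1$ and $u_iu_{i+1}$. It sends both $u_i$ and $u_{i+1}$ to $(u_i+q^2u_{i+1})/(1+q^2)$, by counting lines in $\mathbb F_{q^2}^2$. Subtracting from the identity and scaling gives the operator
$$\partial_i(A+Bu_i+Cu_{i+1}+Du_iu_{i+1})=(q^2B-C)(u_i-u_{i+1}).$$
Define $\iota_i:\mathcal P_{n-2}\to\mathcal P_n$ by
$$\iota_iP=(u_i-u_{i+1})\,P(u_1,\dots,u_{i-1},q^2u_{i+2},\dots,q^2u_n).$$
Direct substitution gives
$$\partial_{i+1}\iota_i=-q^2\iota_{i+1},\qquad\partial_{i-1}\iota_i=-\iota_{i-1}. \tag{9.3}$$

*Spanning.* We show by induction that a polynomial $P$ vanishing at all types is zero. In positions $i,i+1$,
$$P(q^2u,q^2u)-(1+q^2)P(q^2u,u)+q^2P(u,u)=(1-q^2)\,u\,(q^2B-C).$$
Write $\partial_iP=\iota_iP'$. Given a type of length $n-2$, raise its first $i-1$ entries by two. Then insert $(a+2,a+2)$, $(a+2,a)$ or $(a,a)$, where $a$ is an adjacent original entry, or $0$ if $n=2$. All three results are types.

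So $P'$ vanishes at all types, and $\partial_iP=0$ for every $i$. Hence $P=\sum_jc_j\sum_{|S|=j}\prod_{i\in S}q^{2i}u_i$. The $n+1$ constant types force all $c_j=0$. Thus the $e_s$ span $\mathcal H$, and $\mathcal H^*=\mathcal P_n$.

*Separation.* We evaluate the test functional with $T_0=1_k$ and $T_1=1_{n-k}$ on $e_s$. A unit has density $1-\zeta^{-d}$ in a self-dual lattice of rank $d$. Split off $v_1,\dots,v_k$ in turn, and then $v_n,\dots,v_{k+1}$. Each vector splits off from all the lattices still in use. Up to a nonzero constant, the result is
$$\prod_{j\le k}(1-\zeta^{s_j+j-1-n})\prod_{j>k}\zeta^{s_j}(1-\zeta^{n-j-s_j}).$$
This is proportional to
$$\lambda_k=\prod_{j\le k}(1-\zeta^{j-1}u_j)\prod_{j>k}(1-\zeta^ju_j).$$

Let $E_{n,k}$ be the space generated from $\lambda_k$ by the $\partial_i$ with $i\neq k$. The group $\mathrm{GL}_k(O)\times\mathrm{GL}_{n-k}(O)$ is normalized by $w_S$ and permutes the test matrices. So the span of the test functionals contains $E_{n,k}$. We show by induction that $\sum_kE_{n,k}=\mathcal P_n$.

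For $k\le n-2$, the polynomial $\partial_1\lambda_{k+2}$ is a nonzero multiple of $\iota_1\lambda_k$, and $\partial_{n-1}\lambda_k$ is a nonzero multiple of $\iota_{n-1}\lambda_k$. Here the argument of $\iota$ has $n-2$ variables. Operators in disjoint positions commute, so
$$\iota_1E_{n-2,k}\subset E_{n,k+2},\qquad\iota_{n-1}E_{n-2,k}\subset E_{n,k}.$$
By (9.3), the first inclusion holds for all $\iota_i$ with $i\le k+1$, and the second for all $\iota_i$ with $i\ge k+1$.

By induction, $\sum_kE_{n,k}$ therefore contains every $\iota_i\mathcal P_{n-2}$. These images span the kernel of restriction to $u_1=\dots=u_n=u$. The restrictions
$$\lambda_k(u,\dots,u)=\prod_{0\le j\le n,\ j\ne k}(1-\zeta^ju)$$
form a basis of the polynomials of degree at most $n$. ∎

*Proof of Theorem B.* The formula follows from (9.1) and the spanning statement of Lemma 9.1. By the separation statement, it remains to show that the intersection is empty at every test pair.

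At a point of the intersection, $x_1,\dots,x_k$ split off a principally polarized factor of $X_{\Lambda_k}$. So $t_k\le n-k$. Apply the same argument to $X_{\Lambda_{k+1}^\vee}$, with its polarization multiplied by $\pi$. It gives $t_{k+1}\ge n-k$.

Since $n\ge t_1\ge\dots\ge t_n\ge0$, some $t_i$ equals $n-k$. But $t_i$ has the parity of $V$, while $n-k$ has the parity of $\mathbb V$. ∎

### 9.3. Proof of Corollary C

After reordering, we are in Theorem B with $t_{2l-1}=t_{2l}=n+1-2l$ and $S_0=\{2,4,\dots,n\}$. For types with $s_{2l-1}=s_{2l}$, put $\tilde e_s=\zeta^{-\sum_ls_{2l}}e_s$. Then $w_{S_0}\tilde e_s=\phi_s^{S_0}$. We construct the correction term for $\tilde e_t$.

Put $\sigma_l(b)=|S(b)\cap[1,2l]|-l$, and for $a\in\mathbb Z$ define
$$\Pi_a=(1-\zeta^{-a})\,(1-\zeta^{-a-\sigma_m})\prod_{l=1}^{m-1}\big(1-\zeta^{-2(a+\sigma_l)}\big).$$
Let $f$ be the Fourier transform of $\Phi_{\tilde e_t}\sum_{a>0}(\Pi_a-1)$, restricted to matrices represented by $\mathbb V$.

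By (9.2), multiplying $\Phi_{\tilde e_s}$ by $\zeta^{-2\sigma_l}$ lowers the first $2l$ entries of $s$ by two. Multiplying by $\zeta^{-\sigma_m}$ lowers all entries by one. So $f$ is a combination of the densities of $\tilde e_s$ for types $s\le t$.

The terms belonging to $\mathbb V$ use $\zeta^{-\sigma_m}$ and some $k-1$ of the factors $\zeta^{-2\sigma_l}$. They correspond exactly to the sequences $\beta$ in Corollary C. Their coefficients are
$$(-1)^k\sum_{a>0}(1-\zeta^{-a})\zeta^{-a(2k-1)}=-(-1)^k\Big(\frac1{q^{2k-1}+1}+\frac1{q^{2k}-1}\Big).$$

We check the test pairs. The size $j$ of $T_0$ is even. If $j<n$, then $s_{j+1}\le t_{j+1}<n-j$. Since $T_1$ has rank $n-j$ modulo $\pi$, all the density polynomials involved vanish identically.

It remains to treat $S=\emptyset$ and unimodular $T$. We have $\sigma_0=0$ and $|\sigma_l-\sigma_{l-1}|\le1$. So $\Pi_a=0$ for every $a$ between $0$ and $-\sigma_m$ inclusive. Also $\nu(\pi b)=\nu(b)-|S(b)|$. Therefore
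$$-\nu(b)+\sum_{a>0}(\Pi_a-1)=-\nu(\pi b)-m+\sum_{a>0}(\Pi_{a-\sigma_m}-1).$$

Multiply by $\Phi_{\tilde e_t}$ and take Fourier transforms. The left side gives $\operatorname{Den}'(T,\tilde e_t)+f(T)$. The first term on the right gives the derivative of the density polynomial formed with $\pi$-scaled hyperbolic planes. The other terms give densities of types $s\ge t$. Since $t_n=1$, all these lattices have rank less than $n$ modulo $\pi$. They represent no unimodular $T$, so the right side vanishes.

By Theorem B, $f$ is the correction term. Finally, the stabilizer of a type-one lattice has volume $q^{-n}(q+1)\prod_{i<n}(1-\zeta^{-i})$, computed from the density of its own Gram matrix. Dividing by the number of maximal isotropic flags in $\mathbb F_{q^2}^{n-1}$ gives
$$\operatorname{vol}(K)=q^{-2m^2-m}(q+1)^2(q^2-1)^{m-1}.\qquad∎$$

For $m=1$, the same correction term gives Sankaran's formula, as quoted in [C3, Example 3.3].

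## 10. Hecke translates must be intersected on a common model

Let $n=3$, let $\Xi\subset V$ be self-dual, and let $h$ be the atomic Hecke operator of type two. Thus $h1_\Xi$ is a multiple of $1_\Xi$ plus $\sum1_\Lambda$, where $\Lambda$ runs over the self-dual neighbours of $\Xi$. Take a basis of $\mathbb V$ with
$$T(x)=\begin{pmatrix}1&\pi^{-1}&\pi^{-1}\\ \pi^{-1}&1&\pi^{-1}\\ \pi^{-1}&\pi^{-1}&1\end{pmatrix},\qquad\operatorname{val}\det T(x)=-3 .$$

On $\mathcal N_\Xi$, the push–pull divisor $hZ(x_i)$ is supported on the flat divisor $Z(\pi x_i)$, so it is determined by its generic fibre. A vector of unit norm in $\pi^{-1}\Xi\setminus\Xi$ lies in exactly one neighbour. Hence $hZ(x_i)=Z(\pi x_i)+cZ(x_i)$ for a constant $c$.

The divisors $Z(x_1)$ and $Z(x_2)$ miss $Z(x_3)$. The vectors $\pi x_1,\pi x_2,x_3$ span a vertex lattice of type one. Therefore
$$hZ(x_1)\cdot hZ(x_2)\cdot Z(x_3)=1 .$$
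Defining $hZ(x_i)$ in $K$-theory only adds terms of codimension at least two, which do not affect this number.

On the other hand, $\operatorname{Den}(T(x),h1_\Xi\otimes h1_\Xi\otimes1_\Xi,X)$ is identically zero. To see this, suppose $v_1,v_2\in\pi^{-1}\Xi\oplus\mathbb H^r$ and $v_3\in\Xi\oplus\mathbb H^r$ have Gram matrix $T(x)$.

The reductions of $\pi v_1$ and $\pi v_2$ span a totally isotropic subspace of the three-dimensional space $\Xi/\pi\Xi$, so they are proportional. Both pair to $1$ with $v_3$, so they are equal. Then $v_1-v_2\in\Xi\oplus\mathbb H^r$, although its norm $2-2\pi^{-1}$ is not integral.

So the identity of [H2, §1.2] fails in this case. Theorem A gives the corrected statement for all $n$ and all Hecke operators: one intersects the divisors $Z(x_i,h_i1_\Xi)$ on a model carrying all the lattices involved.
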